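\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\QI}{\operatorname{QI}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\cS}{\mathcal S}
\newcommand{\F}{\mathbb F}

\title{Negatively curved groups \emph{vs} automaton groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterise the automaton groups among acylindrically hyperbolic groups without nontrivial
finite normal subgroups. They are exactly those that act properly and vertex-transitively on a
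locally finite graph and have trivial normal core in a finitely generated commensurating group of
automorphisms of that graph. In particular, every minimal Mealy automaton generating a torsion-free
acylindrically hyperbolic group, for instance a nonabelian free group, becomes bireversible once
some superfluous letters are deleted. The criterion excludes many classical automatic groups. In the
other direction, we construct bireversible automata generating hyperbolic groups of arbitrarily
large dimension, and we show that every virtually compact special group embeds in a group generated
by a bireversible automaton. The main tools are bounded cohomology and the compact monoid generated
by the dual automaton.
\end{abstract}

\section{Introduction}\label{sec-intro}

Finite transducers describe infinite groups in two ways. In an automatic group~\cite{Epstein} they
carry out multiplication on normal forms. In an automaton group their states are the generators,
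acting on a rooted tree. Picantin~\cite{Picantin} connected the two notions for monoids, by turning
a large class of greedy normal forms into faithful actions by Mealy automata. His automata are in
general not invertible, and the comparison for groups was left open.

\subparagraph*{Two sources of examples}
The standard automatic groups come from negative curvature. Many of them are acylindrically
hyperbolic~\cite{Osin}: this holds for non-elementary hyperbolic groups, most mapping class groups,
and most $3$-manifold groups. Automaton groups of this kind have been hard to find. The classical
examples are free groups and free products of finite groups~\cite{GM,VV}. They come from
\emph{bireversible} automata, a special class that encodes commensurations of
trees~\cite{MNS,GM} and, more generally, of Cayley graphs~\cite{Francoeur}. D'Angeli and
Rodaro~\cite{DR} looked for other automata generating free groups, and found some that are not
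bireversible.

\subparagraph*{Related open problems}
Two problems motivate~\cite{Picantin}, where \emph{self-similar group} means automaton group.
\begin{quote}
\textbf{Problem A.} Are hyperbolic groups self-similar? What prevents a group from being
self-similar?

\textbf{Problem B.} Do the braid groups embed in automaton groups?
\end{quote}
Kapovich~\cite{Kapovich} studied a version of Problem~A in which infinitely many states are allowed,
and related it to arithmeticity for lattices in Lie groups. A hyperbolic group that is not
residually finite, hence not an automaton group, has recently been announced~\cite{OpenAI}. Neither
result says which hyperbolic groups \emph{are} automaton groups. Asynchronous transducers behave
quite differently: they realise every hyperbolic group~\cite{BBM} and many other automatic
groups~\cite{CA}.

\subparagraph*{Our contributions}
We answer Problem~A, in the sense of~\cite{Picantin}, by a necessary and sufficient condition.
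It applies to every acylindrically hyperbolic group without nontrivial finite normal subgroups
(Theorem~\ref{thm-main}). It says that commensurating automorphisms of a graph are the only source
of automaton structures on such a group. No assumption is made on the automaton, and in particular
it need not act transitively on its alphabet.

For torsion-free groups, the theorem takes a purely automata-theoretic form: any minimal generating
automaton is a bireversible generating automaton with some letters added
(Corollary~\ref{cor-bireversible}). To our knowledge this is new even for free groups.

Both sides of the criterion are well populated. It excludes mapping class groups, outer automorphism
groups of free groups, non-geometric $3$-manifold groups, and hyperbolic groups with a nontrivial
JSJ decomposition; precise statements are in Section~\ref{sec-ex}. On the other hand, every graph
product of Klein four-groups is generated by an explicit bireversible automaton
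(Theorem~\ref{thm-klein}). This gives what appear to be the first one-ended hyperbolic automaton
groups. It also embeds every virtually compact special group in a bireversible automaton group
(Corollary~\ref{cor-special}).

We do not settle Problem~B. Our obstruction concerns being an automaton group, and says nothing
against being a subgroup of one.

\subparagraph*{Organisation}
Section~\ref{sec-prelim} explains the phenomenon on small automata. Section~\ref{sec-mealy} fixes
the notation for Mealy automata, and Section~\ref{sec-geom} collects the geometry.
Section~\ref{sec-main} proves the characterisation. Section~\ref{sec-ex} contains the constructions
and the obstructions.

\section{A preliminary example}\label{sec-prelim}

Fix a letter $b$. Reading $b$ sends each product of states to another product of states, and so
defines a map $f_b$ from the generated group to itself. This map never increases distances in the
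Cayley graph. Here are three of its possible behaviours.

The binary adding machine generates $\mathbb Z$. Adding $n$ to the digit $b$ leaves the carry
$f_b(n)=\lfloor (n+b)/2\rfloor$. The map $f_b$ is injective on $2\mathbb Z$, the stabiliser of $b$.
Yet it is two-to-one on $\mathbb Z$, and its iterates collapse longer and longer intervals.

Aleshin's automaton generates the free group of rank three~\cite{VV}. It is bireversible, and each
$f_b$ is an automorphism of the Cayley tree. Nothing is collapsed.

Finally, add to Aleshin's automaton an identity state and a letter $\#$, which every state copies
before moving to the identity state. The group is unchanged, but $f_\#$ is constant.

We shall prove that in negative curvature letters of the third kind, those with a kernel, can always
be discarded. Bounded cohomology then rules out the unbounded collapsing seen in the adding machine.
Up to a finite subgroup, only the second behaviour remains.

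\section{Mealy automata and section maps}\label{sec-mealy}

\begin{definition}
A \emph{Mealy automaton} consists of a finite stateset $Q$, a finite alphabet $\Sigma$, and a map
$Q\times\Sigma\to Q\times\Sigma$, written $(q,b)\mapsto(q|_b,\,b\cdot q)$. It is \emph{invertible}
if each map $b\mapsto b\cdot q$ is bijective. It is \emph{bireversible} if, in addition, each map
$q\mapsto q|_b$ and the map $(q,b)\mapsto(q|_b,\,b\cdot q)$ are bijective.
\end{definition}

States act on $\Sigma^*$ and on infinite words, on the right, by
$(bw)\cdot q=(b\cdot q)(w\cdot q|_b)$. The automaton is \emph{minimal} if distinct states act
differently.

\begin{definition}
The group \emph{generated} by an invertible Mealy automaton is the group of permutations of
$\Sigma^*$ generated by its states. An \emph{automaton group} is a group isomorphic to one of these.
\end{definition}

Let $G$ be generated by such an automaton. The \emph{section} $g|_w\in G$ is defined by
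$(wv)\cdot g=(w\cdot g)(v\cdot g|_w)$. The \emph{section maps} $f_w\colon G\to G$,
$g\mapsto g|_w$, are the maps induced by the dual automaton. They satisfy
\begin{equation}\label{eq-cocycle}
f_w(1)=1,\qquad f_w(xy)=f_w(x)\,f_{w\cdot x}(y),\qquad f_{uv}=f_v\circ f_u .
\end{equation}
In particular $f_w$ is a homomorphism on the stabiliser $G_w$ of $w$, which has finite index in $G$.

Let $S\subset G$ consist of the states, their inverses, and $1$. Write $|g|$ for the word length
with respect to $S$, put $d(x,y)=|x^{-1}y|$, and let $B(r)$ be the ball of radius $r$ about $1$.
Since $S$ is closed under taking sections, \eqref{eq-cocycle} shows that every $f_w$ is
$1$-Lipschitz.

We shall use the following fact, which is immediate by induction on the length of words. If a set of
products of states fixes every letter and is closed under taking sections, then it acts trivially.

\section{Negative curvature and flexible structures}\label{sec-geom}

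An isometric action on a metric space is \emph{acylindrical} if, for each $\varepsilon$, there are
$R$ and $N$ such that any two points at distance at least $R$ are both moved at most $\varepsilon$
by at most $N$ elements. A group is \emph{acylindrically hyperbolic} if it acts acylindrically on a
Gromov hyperbolic space with two independent loxodromic elements~\cite{Osin}. We fix such an action,
and call a subgroup \emph{non-elementary} if it contains two independent loxodromics.

An element $\gamma$ of a finitely generated group is \emph{Morse} if $i\mapsto\gamma^i$ is a
quasi-isometric embedding, and quasi-geodesics of the Cayley graph with endpoints on
$\langle\gamma\rangle$ stay within a distance of $\langle\gamma\rangle$ that depends only on their
constants. The next statement lists everything we import about these groups.

\begin{theorem}\label{thm-known}
Let $G$ be a finitely generated acylindrically hyperbolic group.
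\begin{enumerate}
\item {\rm\cite{Osin,DGO}} An infinite normal subgroup of a non-elementary subgroup is
non-elementary. The centraliser of a loxodromic element is virtually cyclic.
\item {\rm\cite{Sisto}} Loxodromic elements are Morse. In particular, there are Morse elements
$\gamma_1,\gamma_2$ with $\langle\gamma_1\rangle\cap\langle\gamma_2\rangle=1$.
\item {\rm\cite{Hamenstadt,HO}} $H^2_b(G,\ell^2G)\ne0$. That is, there is a bounded equivariant
cocycle $\omega\colon G^3\to\ell^2G$ which is not the coboundary $\delta\beta$ of any bounded
equivariant map $\beta\colon G^2\to\ell^2G$.
\end{enumerate}
\end{theorem}

Here cochains are homogeneous, and $G$ acts on the real Hilbert space $\ell^2G$ by
$(g\varphi)(p)=\varphi(g^{-1}p)$. We record two standard consequences, for $G$ as in the theorem.

\begin{lemma}\label{lem-normal}
In a non-elementary subgroup, finitely many infinite normal subgroups have infinite intersection.
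If $G$ has no nontrivial finite normal subgroup, then all its nontrivial conjugacy classes are
infinite.
\end{lemma}

\begin{proof}
Let $N,N'$ be infinite normal subgroups, and let $\gamma\in N$ be loxodromic. The $N'$-conjugates of
$\gamma$ lie in $\gamma(N\cap N')$. If this set were finite, a finite-index subgroup of $N'$ would
centralise $\gamma$, which is impossible since $N'$ is non-elementary. For the second claim, the
elements with finite conjugacy class form a normal subgroup without loxodromics. It is therefore
finite, hence trivial.
\end{proof}

\begin{lemma}\label{lem-morse}
For each Morse element $\gamma$ there is a constant $R$ with the following property. Let $r\ge0$,
let $i,j$ be large enough in terms of $r$, and let $\pi$ be a geodesic whose endpoints are within
$r$ of $g\gamma^{-i}$ and $g\gamma^{j}$. Then $\pi$ passes within $R$ of $g$, and each vertex of
$\pi$ at distance more than $2r$ from both endpoints is within $R$ of $g\langle\gamma\rangle$.
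\end{lemma}

\begin{proof}
Let $p,p'$ be vertices of $\pi$ closest to $g\gamma^{-i}$ and $g\gamma^j$. They are within $2r$ of
the endpoints of $\pi$. Once $d(p,p')\ge4r$, the path
$[g\gamma^{-i},p]\,\pi[p,p']\,[p',g\gamma^j]$ is a $(3,0)$-quasi-geodesic. So $\pi[p,p']$ stays
uniformly close to $g\langle\gamma\rangle$. Along it, the exponent of a nearest point $g\gamma^k$
changes by uniformly bounded steps, from a negative value to a positive one. Hence $\pi[p,p']$ passes
uniformly close to $g$.
\end{proof}

Recall that $\Lambda$ \emph{commensurates} a subgroup $G$ if $G\cap cGc^{-1}$ has finite index in
$G$ for every $c\in\Lambda$.

\begin{definition}\label{def-flexible}
A \emph{flexible structure} on a group $G$ consists of a connected locally finite graph $X$ and
groups $G\le\Lambda\le\Aut(X)$ such that:
\begin{itemize}
\item $G$ acts transitively on the vertices of $X$, with finite stabilisers;
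\item $\Lambda$ is finitely generated and commensurates $G$;
\item no nontrivial subgroup of $G$ is normal in $\Lambda$.
\end{itemize}
\end{definition}

\section{From a self-similar structure to a flexible structure}\label{sec-main}

We begin with the easy direction. It needs no curvature, and is the familiar passage from
commensurations to automata~\cite{MNS,GM,Francoeur}.

\begin{lemma}\label{lem-easy}
A group with a flexible structure is an automaton group.
\end{lemma}

\begin{proof}
Fix a vertex $o$ and a finite symmetric generating set $T\ni1$ of $\Lambda$. By commensuration,
$GTG$ is a finite union of cosets $Gb$. By transitivity, we can choose a set $\Sigma$ of
representatives of these cosets that fix $o$. For $b\in\Sigma$ and $g\in G$, define $g|_b\in G$ and
$b\cdot g\in\Sigma$ by
\[ b\,g=(g|_b)\,(b\cdot g). \]
These rules define an action of $G$ on $\Sigma^*$. We have $d_X(o,g|_b\,o)=d_X(o,go)$. So the finite
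generating set $\{g:d_X(o,go)\le1\}$ is the stateset of a Mealy automaton inducing this action.

Let $M$ be the kernel of the action. For $g\in M$ and $b\in\Sigma$ we have $bgb^{-1}=g|_b\in M$.
Hence every element of $G\Sigma\supset T$ conjugates $M$ into itself. So $M$ is normal in $\Lambda$,
and is trivial.
\end{proof}

For the converse, assume until Theorem~\ref{thm-main} that $G$ is acylindrically hyperbolic, has no
nontrivial finite normal subgroup, and is generated by a Mealy automaton with alphabet $\Sigma$. Put
\begin{align*}
\Sigma_0&=\{b\in\Sigma: f_b\text{ is injective on }G_b\},\\
D&=\{g\in G: g\text{ fixes every letter, and }g|_b=1\text{ for all }b\notin\Sigma_0\}.
\end{align*}

\begin{lemma}\label{lem-letters}
The set $\Sigma_0$ is nonempty and $G$-invariant, and $D$ is an infinite normal subgroup of $G$.
For $w\in\Sigma_0^*$, the fibres of $f_w$ are finite.
\end{lemma}

\begin{proof}
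For $h\in G_b$ and $x\in G$ we have $f_{b\cdot x}(x^{-1}hx)=f_b(x)^{-1}f_b(h)f_b(x)$. So $\Sigma_0$
is invariant and $D$ is normal. Let $G_1$ be the finite-index subgroup fixing every letter. For
$b\notin\Sigma_0$, the kernel of $f_b$ on $G_b$ is a nontrivial normal subgroup of $G_b$. It is
infinite, since nontrivial conjugacy classes are infinite. It therefore meets $G_1$ in an infinite
normal subgroup of $G_1$, and $D$ is infinite by Lemma~\ref{lem-normal}. If $\Sigma_0$ were empty,
$D$ would act trivially.

By induction on the length of $w\in\Sigma_0^*$, the map $f_w$ is injective on $G_w$.
By~\eqref{eq-cocycle} it is then injective on each of the finitely many cosets $G_wx$.
\end{proof}

Let $\mu$ be the uniform product measure on $\Sigma_0^{\mathbb N}$. It is $G$-invariant. Write
$\xi_m$ for the prefix of length $m$ of an infinite word $\xi$. Put $x\sim_\xi y$ if
$f_{\xi_m}(x)=f_{\xi_m}(y)$ for some $m$, and hence for all larger $m$. Let $C(\xi)$ be the class of
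$1$. By~\eqref{eq-cocycle}, the class of $x$ is $x\,C(\xi\cdot x)$.

For the adding machine these classes are infinite. The next proposition excludes this. Its proof
adapts the vanishing of bounded cohomology with regular coefficients in the presence of an infinite
amenable normal subgroup (see~\cite{MS}). Finite fibres take the place of amenability, and the
finiteness of the automaton takes the place of normality.

\begin{proposition}\label{prop-finite}
For almost every $\xi$, the set $C(\xi)$ is finite.
\end{proposition}

\begin{proof}
For a finite set $F\subset G$ containing $1$, say that $x$ and $y$ are $(F,m,\xi)$-equivalent if
$f_{\xi_m}(xg)=f_{\xi_m}(yg)$ for all $g\in F$. Let $C^F_m(\xi)$ be the class of $1$, and write
$C_m$ for $C_m^{\{1\}}$. These sets are finite and increase with $m$. The class of $x$ is
$x\,C^F_m(\xi\cdot x)$. Thus $u\in C^F_m(\xi)$ if and only if $u^{-1}\in C^F_m(\xi\cdot u)$, and then
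the two sets have the same size. The invariance of $\mu$ now gives, for every measurable $a\ge0$,
\begin{equation}\label{eq-average}
\int a\,d\mu=\int\frac1{|C^F_m(\xi)|}\sum_{u\in C^F_m(\xi)}a(\xi\cdot u)\,d\mu(\xi).
\end{equation}

Suppose that $E=\{\xi:C(\xi)\text{ is infinite}\}$ has positive measure. Since
$f_{\xi_m}(xg)\in f_{\xi_m}(x)B(|g|)$, the set $C_m(\xi)$ is a union of at most
$\kappa=\prod_{g\in F}|B(|g|)|$ classes of $(F,m,\xi)$-equivalence. Apply~\eqref{eq-average} to the
classes $C_m$ and the function $a=1_E/|C^F_m|$. For $u\in C_m(\xi)$ we have
$1_E(\xi\cdot u)=1_E(\xi)$, so we obtain
\begin{equation}\label{eq-large}
\int_E\frac{d\mu}{|C^F_m|}\ \le\ \kappa\int_E\frac{d\mu}{|C_m|}\ \longrightarrow\ 0
\qquad(m\to\infty).
\end{equation}
Hence $\bigcup_mC^F_m(\xi)$ is infinite for almost every $\xi\in E$. For $g\in F$, its right
translate by $g$ lies in the $\sim_\xi$-class of $g$, so $\xi\cdot g\in E$. Thus $E$ is $G$-invariant
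up to a null set. Let $\nu$ be the normalised restriction of $\mu$ to $E$. It is invariant, and so it
also satisfies~\eqref{eq-average}.

Take $\omega$ as in Theorem~\ref{thm-known}, with all values of norm at most $1$. Extend it
multilinearly to finitely supported probability measures on $G$. Given $\xi$ and $m$, let $\bar x$ be
the uniform measure on the fibre of $f_{\xi_m}$ containing $x$. Put
\[
\omega^\xi_m(x,y,z)=\omega(\bar x,\bar y,\bar z),\qquad
\beta^\xi_m(x,y)=\omega(x,\bar x,\bar y)-\omega(x,y,\bar y).
\]
As $\omega$ is a cocycle, the prism formula gives $\delta\beta^\xi_m=\omega^\xi_m-\omega$. Moreover,
\begin{equation}\label{eq-equivariant}
\omega^\xi_m(gx,gy,gz)=g\,\omega^{\xi\cdot g}_m(x,y,z),
\end{equation}
and likewise for $\beta^\xi_m$. The $\nu$-averages $\omega_m$ and $\beta_m$ are therefore
equivariant. They satisfy $\|\beta_m\|\le2$ and $\delta\beta_m=\omega_m-\omega$.

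We claim that $\omega_m(x,y,z)(p)\to0$ for all $x,y,z,p\in G$. By equivariance we may take $p=1$.
Let $F=\{1,x,y,z\}$ and $a(\xi)=\omega^\xi_m(x,y,z)(1)^2$. For $u\in C^F_m(\xi)$, the points
$ux,uy,uz$ lie in the same fibres as $x,y,z$. So~\eqref{eq-equivariant} gives
\[
a(\xi\cdot u)=\omega^\xi_m(ux,uy,uz)(u)^2=\omega^\xi_m(x,y,z)(u)^2 .
\]
The sum of these numbers over $u\in C^F_m(\xi)$ is at most $\|\omega^\xi_m(x,y,z)\|^2\le1$.
By~\eqref{eq-average} and~\eqref{eq-large},
\[ \int a\,d\nu\le\int\frac{d\nu}{|C^F_m|}\longrightarrow0, \]
and the claim follows from the Cauchy--Schwarz inequality.

A subsequence of $(\beta_m)$ converges coordinatewise to a bounded equivariant cochain $\beta$. It
satisfies $\delta\beta=-\omega$, contrary to the choice of $\omega$.
\end{proof}

We next pass from this almost sure statement to a uniform one. Let $\cS$ be the closure of
$\{f_w:w\in\Sigma_0^*\}$ under pointwise convergence. Its elements are $1$-Lipschitz and fix $1$, so
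they map each $B(r)$ into itself. Thus $\cS$ is a compact monoid under composition.
By~\eqref{eq-cocycle}, together with $z$ it contains each \emph{shift}
\begin{equation}\label{eq-shift}
z^g\colon x\longmapsto z(g)^{-1}z(gx),\qquad g\in G.
\end{equation}
Fix $\gamma_1,\gamma_2$ as in Theorem~\ref{thm-known}. Call a nonnegative sequence indexed by
$\mathbb Z$ \emph{recurrent} if its lower limits at $+\infty$ and at $-\infty$ are both finite.

\begin{lemma}\label{lem-idempotent}
There is an idempotent $e\in\cS$ with the following properties, where $Y=e(G)$ and
$\rho(x)=d(x,e(x))$.
\begin{enumerate}
\item For every $z\in\cS$, the map $ez$ restricts to an isometry of $Y$ onto itself.
\item For all $x,h\in G$ and $\gamma\in\{\gamma_1,\gamma_2\}$, the sequence
$\rho(\gamma^i)+\rho(x\gamma^i)+\rho(h\gamma^i)$ is recurrent.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $g$, the sequence $g|_{\xi_m}$ is a Markov chain on the finite set $B(|g|)$. Almost surely,
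it either reaches $1$ or enters the set of elements from which $1$ cannot be reached. Apply this to
$g=x^{-1}y$ and the word $\xi\cdot x$. For almost every $\xi$ we obtain:
\begin{quote}
(a) if $x\not\sim_\xi y$, then $f_wf_{\xi_m}(x)\ne f_wf_{\xi_m}(y)$ for all large $m$ and all
$w\in\Sigma_0^*$.
\end{quote}
Put $\Delta(\xi)=\sup\{|u|:u\in C(\xi)\}$. By Proposition~\ref{prop-finite} it is finite almost
surely, and all the variables $\Delta(\xi\cdot g)$ have the same law. So the probability that a sum
of three of them exceeds $r$ tends to $0$ as $r\to\infty$, uniformly in the three elements. By Fatou's
lemma, for almost every $\xi$:
\begin{quote}
(b) all the sequences
$\Delta(\xi\cdot\gamma^i)+\Delta(\xi\cdot x\gamma^i)+\Delta(\xi\cdot h\gamma^i)$ are recurrent.
\end{quote}

Choose $\xi$ satisfying (a) and (b), and let $f\in\cS$ be a limit point of the maps $f_{\xi_m}$.
By~(a), for every $z\in\cS$ the fibres of $zf$ are exactly the $\sim_\xi$-classes. On each ball the
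iterates $f^{n!}$ eventually agree with an idempotent map. They therefore converge to an idempotent
$e\in\cS f$. For every $z\in\cS$, the maps $ze$ and $e$ have the same fibres. In other words, every
element of $\cS$ is injective on $Y$.

Hence $ez$ permutes each finite set $Y\cap B(r)$. A $1$-Lipschitz permutation of a finite metric
space is an isometry, which proves~(1). Since $e(e(x))=e(x)$, we have $e(x)\sim_\xi x$. Therefore
$\rho(x)\le\Delta(\xi\cdot x)$, and (2) follows from~(b).
\end{proof}

\begin{lemma}\label{lem-shadow}
There is a finite set $\Phi\subset G$ with the following property. Let $z\in\cS$ and $h\in G$.
If the sequence $\rho(\gamma^i)+d\bigl(eze(\gamma^i),h\gamma^i\bigr)$ is recurrent for both
$\gamma=\gamma_1$ and $\gamma=\gamma_2$, then $h\in\Phi$.
\end{lemma}

\begin{proof}
Let $R$ satisfy Lemma~\ref{lem-morse} for both elements, and fix one of them, $\gamma$. There are $r$
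and arbitrarily large $i,j$ such that the sequence is at most $r$ at $-i$ and at $j$. Join
$e(\gamma^{-i})$ to $e(\gamma^j)$ by a geodesic. Applying the $1$-Lipschitz retraction $e$, we may
assume that all its vertices lie in $Y$. By Lemma~\ref{lem-morse}, one of them, $v$, lies in $B(R)$.

By Lemma~\ref{lem-idempotent}(1), the image of this geodesic under $ez$ is a geodesic. Its endpoints
are within $r$ of $h\gamma^{-i}$ and $h\gamma^j$. It contains the vertex $ez(v)\in B(R)$, which is
far from both endpoints when $i$ and $j$ are large. By Lemma~\ref{lem-morse} again,
$d(1,h\langle\gamma\rangle)\le2R$. Consequently
\[ h^{-1}\in\langle\gamma_1\rangle B(2R)\cap\langle\gamma_2\rangle B(2R). \]
This set is finite, because a right coset of $\langle\gamma_1\rangle$ and a right coset of
$\langle\gamma_2\rangle$ share at most one element.
\end{proof}

Let $\QI(G)$ be the group of quasi-isometries of $G$ modulo bounded distance, and write $[z]$ for the
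class of $z$. Left translations embed $G$ in $\QI(G)$, since nontrivial conjugacy classes are
infinite.

\begin{proposition}\label{prop-group}
Every $z\in\cS$ is a quasi-isometry. The set $K=\{[z]:z\in\cS\}$ is a subgroup of $\QI(G)$, and
$G\cap K$ is finite.
\end{proposition}

\begin{proof}
Given $x\in G$, put $z=e^x$ and $h=e(x)^{-1}x$. Then $d(z(y),hy)=\rho(xy)$ for all $y$. Passing
through the points $ez(\gamma^i)$ and $e(h\gamma^i)$ gives
\[ d\bigl(eze(\gamma^i),h\gamma^i\bigr)\le\rho(\gamma^i)+\rho(x\gamma^i)+\rho(h\gamma^i). \]
By Lemmas~\ref{lem-idempotent}(2) and~\ref{lem-shadow}, we have $h\in\Phi$. As $\rho(x)=|h|$, the
function $\rho$ is bounded.

So each $z\in\cS$ is at bounded distance from $eze$, which is a quasi-isometry by
Lemma~\ref{lem-idempotent}(1). The map $ez$ permutes each $Y\cap B(r)$. Hence the maps
$(ez)^{n!-1}e$ converge to some $z'\in\cS$ with $ezz'=e$, and $[z']=[z]^{-1}$. Thus $K$ is a group.
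Finally, if $[z]=h\in G$, the sequences in Lemma~\ref{lem-shadow} are bounded, so $h\in\Phi$.
\end{proof}

We can now build the graph.

\begin{theorem}\label{thm-main}
Let $G$ be an acylindrically hyperbolic group with no nontrivial finite normal subgroup. Then $G$ is
an automaton group if and only if it admits a flexible structure.
\end{theorem}

\begin{proof}
One direction is Lemma~\ref{lem-easy}. For the other, keep the notation above.

\emph{The graph.} By~\eqref{eq-shift}, we have $[z]\,g=z(g)\,[z^g]$ in $\QI(G)$. So $KG\subset GK$,
and $L=GK$ is a group. Let $X$ have vertex set $L/K$ and edges $\{lK,lsK\}$, for $l\in L$ and
$s\in S\setminus K$. Put $o=K$. Then
\begin{equation}\label{eq-action}
[z]\,go=z(g)\,o\qquad(z\in\cS,\ g\in G).
\end{equation}
The neighbours of $o$ thus lie in $So$, and $X$ is locally finite. The group $G$ acts transitively on
the vertices, with finite stabiliser $G\cap K$, and $X$ is connected because $S$ generates $G$. The
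kernel of the action of $G$ is finite and normal, hence trivial.

\emph{The commensurating group.} For $b\in\Sigma_0$, let $c_b\in\Aut(X)$ be induced by $[f_b]$.
Let $\Lambda_0$ be generated by the $c_b$, and put $\Lambda=\langle G,\Lambda_0\rangle$. The group
$\Lambda_0$ fixes $o$. By~\eqref{eq-cocycle},
\begin{equation}\label{eq-conj}
c_b\,g\,c_b^{-1}=g|_b\qquad(g\in G_b).
\end{equation}
So $c_bG_bc_b^{-1}$ is a subgroup of $G$. Like $G_b$, it has finitely many orbits of vertices, hence
finite index in $G$. Therefore $\Lambda$ commensurates $G$.

\emph{The normal core.} Suppose that $1\ne M\le G$ is normal in $\Lambda$. Then $M$ is infinite.
By Lemmas~\ref{lem-normal} and~\ref{lem-letters}, the normal subgroup $M\cap D$ is infinite, so it
contains two independent loxodromics. Conjugation by $\Lambda_0$ preserves $M$ and the function
$g\mapsto d_X(o,go)$. Its orbits on $M$ are therefore finite. Let $P\le M$ be generated by the orbits
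of the two loxodromics. Then $P$ is non-elementary, and $\Lambda_0$ acts on it through a finite group.

The subgroup $P\cap D$ is infinite and normal in $P$. By Lemma~\ref{lem-normal}, the intersection $I$
of its finitely many $\Lambda_0$-conjugates is infinite. An element $g\in I$ fixes every letter. Its
section $g|_b$ is trivial for $b\notin\Sigma_0$, and lies in $I$ for $b\in\Sigma_0$
by~\eqref{eq-conj}. So $I$ acts trivially on $\Sigma^*$, a contradiction.
\end{proof}

\begin{corollary}\label{cor-bireversible}
Assume that a minimal Mealy automaton generates a torsion-free acylindrically hyperbolic group $G$.
Then its restriction to the alphabet $\Sigma_0$ is bireversible and still generates $G$. In
particular, if $G$ is transitive on the letters, the automaton itself is bireversible.
\end{corollary}

\begin{proof}
Here $G\cap K=1$. So~\eqref{eq-action} shows that $f_b$ is a bijection of $G$ for each
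$b\in\Sigma_0$. By minimality $Q$ is a subset of $G$, and thus $q\mapsto q|_b$ permutes $Q$. If
$b'=b\cdot q$, then $f_{b'}(q^{-1})=(q|_b)^{-1}$. Hence the pair $(q|_b,b')$ determines $q$, and then
$b$. This proves bireversibility.

Let $M$ be the kernel of the action on $\Sigma_0^*$. By~\eqref{eq-conj}, conjugation by $c_b$ maps
each finite set $\{g\in M:d_X(o,go)\le r\}$ into itself, hence onto itself. So $M$ is normal in
$\Lambda$, and is trivial. The last claim follows from Lemma~\ref{lem-letters}.
\end{proof}

\section{Examples and counterexamples}\label{sec-ex}

We first show that the criterion is met far beyond virtually free groups. Let $\Gamma$ be a finite
simple graph with vertex set $V$, and let $A=\F_2^2$. The \emph{graph product} $G_\Gamma$ is
generated by one copy of $A$ for each vertex, with adjacent copies commuting. Groups of this type
are known to have dense commensurators in the automorphism groups of their buildings~\cite{Haglund}.
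The difficulty is to make finitely many commensurations suffice. We follow the strategy
of~\cite{VV}, which is to prove that the dual automaton is transitive on the words of each pattern.

\begin{theorem}\label{thm-klein}
For every finite simple graph $\Gamma$, the group $G_\Gamma$ is generated by a bireversible
automaton.
\end{theorem}

\begin{proof}
Write $u\perp v$ if the vertices $u$ and $v$ are distinct and not adjacent. A \emph{rule} is a family
$\theta=(\theta_v)_{v\in V}$ of maps $\theta_v\colon A^V\to\GL(A)$ such that $\theta_v(x)$ depends
only on the coordinates $x_u$ with $u\perp v$. The letters are the pairs $(\theta,x)$, where $\theta$
is a rule and $x\in A^V$. The states are the pairs $(v,a)$ with $v\in V$ and $a\in A\setminus\{0\}$.
On reading $(\theta,x)$, the state $(v,a)$ adds $a$ to $x_v$, leaves the rest of the letter unchanged,
and moves to the state $(v,\theta_v(x)a)$. The invertible matrix $\theta_v(x)$ can be read off either
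the input or the output, so the automaton is bireversible.

The defining relators of $G_\Gamma$ are the words $(v,a)^2$, the words $(v,a)(v,a')(v,a+a')$ with
$a\ne a'$, and the words $\bigl((u,a)(v,a')\bigr)^2$ with $u$ and $v$ adjacent. They fix every letter,
and their sections are again defining relators. So $G_\Gamma$ acts, and it remains to prove that the
action is faithful.

Each nontrivial element is represented by a nonempty word $(v_1,a_1)\cdots(v_n,a_n)$ with a
\emph{reduced pattern}: whenever $i<j$ and $v_i=v_j$, there is $l$ with $i<l<j$ and $v_l\perp v_i$.
Taking a section at a letter keeps the pattern and permutes the tuples
$(a_1,\dots,a_n)\in(A\setminus\{0\})^n$. We claim that these permutations generate a transitive
group. This suffices. Indeed, if one word acted trivially, then so would all words with its pattern,
whereas changing $a_n$ alone changes the action on letters.

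We prove the claim by induction on $n$. Put $c=(1,1)\in A$. The induced action on
$(a_1,\dots,a_{n-1})$ is transitive by induction. It is therefore enough to join $(c,\dots,c,c)$ to
$(c,\dots,c,c+p)$, for $p=(1,0)$ and for $p=(0,1)$. Fix $p$. Let $T\in\GL(A)$ exchange $c$ and $c+p$,
and let $\eta\colon A\to\F_2$ be linear with $\eta(c)=0$ and $\eta(p)=1$. Encode the tuples of the form
$a_j=c+s_jp$ by vectors $s\in\F_2^n$. We use two kinds of letters. In both, $x=0$ and all the maps of
the rule except $\theta_v$ are constantly the identity.
\begin{itemize}
\item The choice $\theta_v\equiv T$ acts by $s\mapsto s+\mathbf 1_v$, where $\mathbf 1_v$ is the
indicator vector of $\{j:v_j=v\}$.
\item For $u\perp v$, the choice $\theta_v(y)=T^{\eta(y_u)}$ acts by $s\mapsto s+N_{vu}s$. Here
$(N_{vu}s)_j=\sum_{i<j,\ v_i=u}s_i$ if $v_j=v$, and $(N_{vu}s)_j=0$ otherwise.
\end{itemize}
The translations in the group generated by these maps form a subspace of $\F_2^n$. It contains every
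$\mathbf 1_v$ and is stable under every $N_{vu}$. We must show that it contains $(0,\dots,0,1)$. This
is a subword count, as in the proof of the Magnus embedding.

A \emph{chain} is a sequence of positions $j_1<\dots<j_r$ with $v_{j_l}\perp v_{j_{l+1}}$ for all
$l$. The \emph{height} of a position is the greatest length of a chain ending there. Since the
pattern is reduced, heights strictly increase along the positions carrying a given vertex. Take a
longest chain $i_1<\dots<i_r=n$ ending at $n$, and let $u_l=v_{i_l}$. Then $i_l$ has height $l$.
The $j$-th coordinate of
\[ N_{u_ru_{r-1}}\cdots N_{u_2u_1}\mathbf 1_{u_1} \]
counts, modulo $2$, the chains $j_1<\dots<j_r=j$ carrying the vertices $u_1,\dots,u_r$. In such a
chain, $j_r$ has height at most $r$, because $j_r\le n$ and $v_{j_r}=v_n$. So $j_l$ has height
exactly $l$, which forces $j_l=i_l$ for all $l$. The vector is therefore $(0,\dots,0,1)$.
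\end{proof}

\begin{example}\label{ex-hyperbolic}
The group $G_\Gamma$ is the right-angled Coxeter group on the graph obtained from $\Gamma$ by doubling
each vertex into an edge. It retracts onto the right-angled Coxeter group $W_\Gamma$. By Moussong's
theorem~\cite{Moussong}, each of the two groups is hyperbolic exactly when $\Gamma$ has no induced
square. So every hyperbolic right-angled Coxeter group is a retract of a hyperbolic automaton group.
By~\cite{JS}, there are thus hyperbolic automaton groups of arbitrarily large virtual cohomological
dimension. When $\Gamma$ is a cycle of length at least $5$, the group $G_\Gamma$ is a cocompact
lattice in one of Bourdon's buildings~\cite{Bourdon}. It is one-ended, and its boundary is the Menger
curve.
\end{example}

\begin{corollary}\label{cor-special}
Every virtually compact special group embeds in a group generated by a bireversible automaton. This
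includes every hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex.
\end{corollary}

\begin{proof}
By~\cite{HW,DJ}, some subgroup of finite index $k$ embeds in some $W_\Gamma$, with $\Gamma$ nonempty.
So the whole group embeds in $G_\Gamma\wr\Sym(k)$. Let $(Q,\Sigma)$ be the automaton of
Theorem~\ref{thm-klein}. On the alphabet $\Sigma^k$, take one copy of $Q$ acting on each coordinate.
For each element of $\Sym(k)$, add a state which permutes the coordinates and never changes. This
automaton is bireversible and generates the wreath product. The last assertion follows from Agol's
theorem~\cite{Agol}.
\end{proof}

We turn to obstructions. A finitely generated group is \emph{graphically discrete}~\cite{MSSW} if,
whenever it acts properly and cocompactly on a connected locally finite graph $X$, the group
$\Aut(X)$ has a compact open normal subgroup.

\begin{corollary}\label{cor-obstruction}
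Let $G$ be a finitely generated acylindrically hyperbolic group with no nontrivial finite normal
subgroup. In each of the following cases, $G$ is not an automaton group:
\begin{enumerate}
\item $G$ has finite index in its abstract commensurator;
\item $G$ is graphically discrete;
\item $G$ is hyperbolic, one-ended, not virtually a surface group, and splits over a two-ended
subgroup.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm-main}, it suffices to rule out a flexible structure $(X,\Lambda)$. Let $T\ni1$ be
a finite symmetric generating set of $\Lambda$. The subgroup $H=\bigcap_{c\in T}c^{-1}Gc$ has finite
index in $G$.

In cases (1) and (2) there is a homomorphism $\pi$ on $\Lambda$ which is injective on $G$, and such
that $\pi(G)$ has finite index in $\pi(\Lambda)$. In case~(1), take the map to the abstract
commensurator. In case~(2), take the quotient of $\Aut(X)$ by a compact open normal subgroup; this
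subgroup meets $G$ in a finite normal subgroup, hence trivially. Choose $M\le H$ of finite index with
$\pi(M)$ normal in $\pi(\Lambda)$. For $c\in T$, the subgroups $cMc^{-1}$ and $M$ of $G$ have the same
image, so they are equal. Thus $M$ is normal in $\Lambda$, a contradiction.

In case~(3), Bowditch's JSJ tree~\cite{Bowditch} is nontrivial, has finitely many orbits of edges, and
has two-ended edge groups. It is determined by the topology of $\partial G$. So $\Lambda$ permutes the
commensurability classes of its edge groups. Take one $\Lambda$-orbit of such classes, and represent
its finitely many $G$-orbits by infinite cyclic groups $\langle a_1\rangle,\dots,\langle a_k\rangle$.
Their translation lengths on $X$ are positive and have rational ratios. Passing to powers, we may
assume that they are equal.

Let $J$ be the set of $G$-conjugates of the $a_i^{\pm1}$. For $c\in T$ and $a\in J$, there are $n\ge1$
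and $a'\in J$ with $ca^nc^{-1}=a'^{\,n}$. One value of $n$ works for all $c$ and $a$, since $J$ is a
finite union of $H$-conjugacy classes. Then $\{a^n:a\in J\}$ generates a nontrivial subgroup of $G$
that is normal in $\Lambda$, again a contradiction.
\end{proof}

\begin{example}
Case~(1) applies to the mapping class group of a closed orientable surface of genus at
least~$3$~\cite{Ivanov}, to $\operatorname{Out}(F_n)$ for $n\ge4$~\cite{FH}, and to all their
finite-index subgroups. Case~(2) applies to the fundamental group of any closed orientable
irreducible non-geometric $3$-manifold: such a group is torsion-free, acylindrically
hyperbolic~\cite{MO}, and graphically discrete~\cite{MSSW}.
\end{example}

All the hyperbolic automaton groups that we know of are virtually special. By
Theorem~\ref{thm-main}, the following is essentially a question about commensurators of lattices in
automorphism groups of graphs.
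\begin{quote}
\textbf{Problem C.} Is every hyperbolic automaton group virtually special?
\end{quote}

\end{document}
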